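\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\UU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\ou}{\overline u}
\newcommand{\eps}{\varepsilon}
\newcommand{\lec}{\lesssim}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ri}{\mathrm i}
\newcommand{\ro}{\mathrm o}
\DeclareMathOperator{\curl}{curl}

\title{Failure of the inviscid limit for smooth inflow-outflow data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional Navier--Stokes equations with no force, zero initial velocity, and a prescribed velocity on a permeable boundary. We construct arbitrarily small $C^\infty$ boundary data, independent of the viscosity, for which the solutions in a periodic channel have no limit, even as distributions, when the viscosity tends to zero. In the periodic half-plane we show that two sequences of viscosities lead to two different solutions of the inviscid inflow-outflow problem. Both are smooth except at the one time when the inflow turns into outflow.
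\end{abstract}

\maketitle

\section{Introduction}

This paper is about the vanishing viscosity limit for incompressible flows through a permeable boundary. Let $\TT=\R/2\pi\mathbb Z$, let $\Omega$ be the channel $\TT\times(0,1)$ or the half-plane $\TT\times(0,\infty)$, and consider
\begin{equation}\label{NS}
\begin{split}
\p_tu^\nu+u^\nu\cdot\nabla u^\nu-\nu\Delta u^\nu+\nabla p^\nu&=0,\qquad \nabla\cdot u^\nu=0\qquad\text{in }\Omega,\\
u^\nu&=a\qquad\text{on }\p\Omega,
\end{split}
\end{equation}
with $u^\nu(0)=0$ and a periodic pressure. The boundary velocity $a\in C_c^\infty(\p\Omega\times(0,T);\R^2)$ does not depend on $\nu$. In the channel we assume that $a$ has zero total flux. In the half-plane we require $u^\nu-\langle a_2\rangle e_2$ to have finite energy, where $\langle\cdot\rangle$ is the mean over $\TT$. For each $\nu>0$ there is a unique smooth solution, and it depends continuously on $a$ in the energy norm, uniformly in time. The formal limit of \eqref{NS} is the inviscid inflow-outflow problem
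\begin{equation}\label{E}
\begin{split}
\p_tu+u\cdot\nabla u+\nabla p&=0,\qquad\nabla\cdot u=0\qquad\text{in }\Omega,\\
u\cdot\mathsf n&=a\cdot\mathsf n\qquad\text{on }\p\Omega,\\
u&=a\qquad\text{on the part of }\p\Omega\text{ where }a\cdot\mathsf n<0,
\end{split}
\end{equation}
with $u(0)=0$, where $\mathsf n$ is the outward normal.

Kukavica, O\.za\'nski, and Sammartino \cite{KOS} proved that in the analytic class the normal velocity alone determines a local solution of the Euler equations, even if the inflow and outflow regions touch or move in time. Kukavica, O\.za\'nski, and Xu \cite{KOX} showed that this uniqueness is lost in every Gevrey class of index $s>1$. For smooth data one therefore has to prescribe more at the inflow, such as the vorticity \cite{Y} or the whole velocity \cite{AKM,Pe,GKM}. The second choice is the one inherited from \eqref{NS}. If $a\cdot\mathsf n$ stays away from zero and the data are compatible, then $u^\nu$ converges to the solution of \eqref{E} for a short time; see Alekseenko \cite{Al}, Temam and Wang \cite{TW}, Gie, Hamouda, and Temam \cite{GHT}, and Mazzucato, Wang, and Wei \cite{MWW}.

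These results leave open whether viscosity selects an inviscid flow for general smooth data, where, as in \cite{KOS}, an inflow may become an outflow. Our first result shows that it does not.

\begin{theorem}[Non-existence of the inviscid limit]\label{T1}
Let $\Omega=\TT\times(0,1)$, $T,\delta>0$, and $m\in\mathbb N$. There exist $a\in C_c^\infty(\p\Omega\times(0,T);\R^2)$, with zero flux and $\|a\|_{C^m}\le\delta$, and $\phi\in C_c^\infty(\Omega\times(0,T);\R^2)$ such that the solutions of \eqref{NS} satisfy
\[
\liminf_{\nu\to0}\int_0^T\!\!\int_\Omega u^\nu\cdot\phi<\limsup_{\nu\to0}\int_0^T\!\!\int_\Omega u^\nu\cdot\phi .
\]
\end{theorem}

The flux in our example changes sign once. The lower wall is a strict inflow for $T/6<t<T/2$ and a strict outflow for $T/2<t<5T/6$, and $a=0$ outside of $(T/6,5T/6)$. The same data give a counterexample in $\TT^2\times(0,1)$, by weak-strong uniqueness.

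In the half-plane we also identify the limits.

\begin{theorem}[Two vanishing viscosity solutions]\label{T2}
Let $\Omega=\TT\times(0,\infty)$, $T,\delta>0$, and $m\in\mathbb N$. There exist $a\in C_c^\infty(\p\Omega\times(0,T);\R^2)$ with $\|a\|_{C^m}\le\delta$, two different solutions $u^0,u^1$ of \eqref{E}, and viscosities $\nu_j\to0$ such that
\[
\lim_{j\to\infty}\sup_{t\in[0,T]}\|u^{\nu_{2j+i}}(t)-u^i(t)\|_{L^2(\Omega)}=0,\qquad i=0,1 .
\]
Both solutions are smooth on $\overline\Omega\times([0,T]\setminus\{T/2\})$. They belong to $C([0,T];C^\alpha(\overline\Omega))$ for all $\alpha<1$, and their vorticities belong to $L^\infty(0,T;L^p)$ for all $p<\infty$.
\end{theorem}

Lack of selection by viscosity is known for rough data. We refer to \cite{CCS,HT} for passive scalars, to \cite{BCCDS} for three-dimensional flows with a rough $\nu$-dependent force, and to \cite{ACM} for Vishik's forced solutions \cite{V} with $\nu$-dependent initial data. Non-uniqueness for the unforced planar Euler equations with unbounded initial vorticity was recently obtained in \cite{Ch,Co,HQSZ}, and \cite{HQSZ} reports a manuscript claiming two vanishing viscosity limits from one datum of this kind. To our knowledge, Theorems~\ref{T1} and~\ref{T2} are the first examples for the incompressible Navier--Stokes equations in which all data are smooth and independent of $\nu$.

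We point out two things that we do not prove. First, we do not show that the limit points in the channel solve \eqref{E}. Second, our inviscid flows have $\int\|\nabla u\|_{L^\infty}\dd t=\infty$ near $t=T/2$. The theorems therefore do not decide the no-slip problem for a smooth Euler solution \cite{K}.

We now describe the construction. While the inflow is slowing down to zero, a smooth motion of the wall injects infinitely many shear layers. The $k$-th layer has thickness $1/N_k$ and vorticity $\gamma_k$, where $1\ll\gamma_k\ll N_k$. After the reversal the wall removes the layers one at a time, the thinnest first. Before it is removed, layer $k$ amplifies a given wave $\theta_kS_k$ by the Kelvin--Helmholtz instability. The quadratic self-interaction of this wave reaches layer $k-1$ and leaves there the wave $\theta_k^2S_{k-1}$. The outflow then carries away the amplified wave, while it is still small enough to be computed.

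A very small normal velocity $g$ on the wall can imitate this effect with the opposite sign. If $\sigma_k\in\{0,1\}$ records whether we apply it at stage $k$, then, to leading order,
\begin{equation}\label{parity}
\theta_{k-1}=\theta_k^2-\sigma_k .
\end{equation}
Thus the last layer carries a wave exactly when the number of applied perturbations is odd. We apply them at an infinite, very sparse set of stages. A fixed viscosity responds to only finitely many of them, and the parity of that number keeps changing as $\nu\to0$.

Several ingredients come from earlier work. Quadratic transfer to lower frequencies, with an outcome that depends on a parity, is the mechanism of Palasek \cite{Pa} and of Coiculescu and Palasek \cite{CP}; see also \cite{CDP}. Perturbations that are small in $C^\infty$ and are then amplified by thin layers appear in the blow-up constructions \cite{CM,ABC}. The alternating choice of viscosities is in the spirit of \cite{HT}. The high order expansion of an unstable wave is due to Grenier \cite{G}, and the outflow corrector to \cite{TW}. The new points are the use of the inflow to create the layers from smooth data, the use of the outflow to remove them, and the identity in Section~\ref{sec_transfer} which shows that the transfer coefficient does not vanish.

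\section{The case of the periodic channel}

In this section we prove Theorem~\ref{T1}. We set up the construction in Sections~\ref{sec_prelim} and~\ref{sec_approx}, and deduce the theorem in Section~\ref{sec_T1}. The estimates used there are proved in Sections~\ref{sec_lin}--\ref{sec_layer}. We write $\|\cdot\|=\|\cdot\|_{L^2(\Omega)}$ and $\nabla^\perp=(\p_y,-\p_x)$.

\subsection{Preliminaries}\label{sec_prelim}

For $n\in\R$, the Green function of $n^2-\p_z^2$ on $(Y,\infty)$ is
\[
G_{n,Y}(z,z')=\frac{e^{-|n||z-z'|}-e^{-|n|(z+z'-2Y)}}{2|n|},\qquad G_{0,Y}(z,z')=\min\{z,z'\}-Y .
\]
We use the same symbol for the integral operator. Note that
\begin{equation}\label{Gbounds}
0\le G_{n,Y}(z,z')\le z-Y,\qquad |n|G_{n,Y}(z,z')\le\tfrac12e^{-|n||z-z'|}.
\end{equation}
All layers are rescaled copies of the following profile.

\begin{lemma}[An unstable profile]\label{L_profile}
There exist $\UU\in C^\infty(\R)$ and $\lambda,\xi_*>0$ with the following properties. We have $\UU=-1$ on $(-\infty,1]$, $\UU=0$ on $[4,\infty)$, and $0\le\UU'\le1$. Moreover, $\UU''\ge0$ on $[\frac74,\frac94]$, $\UU''\le0$ on $[\frac{11}4,\frac{13}4]$, and $\UU''=0$ elsewhere. The operators $\cA_\xi\rho=-i\xi(\UU\rho+\UU''G_{\xi,0}\rho)$ on $L^1(1,4)$ satisfy
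\begin{equation}\label{semigroup}
\|e^{s\cA_\xi}\|_{L^1\to L^1}\le C(1+s)^Ce^{\lambda s},\qquad
\|e^{s\cA_{\xi_*}}(\UU''e^{-\xi_*Z})\|_{L^1}\ge C^{-1}e^{\lambda s}
\end{equation}
for all $s\ge0$ and $\xi\in\R$, with $C$ independent of $s$ and $\xi$.
\end{lemma}

We fix an integer $M\ge2$ with $M\lambda\ge2$, set $J=2M+2$, and fix $L\in\mathbb N$ with $2^L\ge2J^2$. The scales are
\[
\gamma_1=2,\qquad N_k=\gamma_k^k,\qquad b_k=N_k^{-k},\qquad\gamma_{k+1}=b_k^{-k}.
\]
Since $\log_2\gamma_k=((k-1)!)^3$, for every fixed $C\in\mathbb N$ and all large $k$ we have
\begin{equation}\label{scales}
\gamma_k^C\le N_k,\qquad N_k^C\le b_k^{-1},\qquad b_k^{-C}\le\gamma_{k+1},\qquad C^{2^k}+(\log\gamma_{k+C})^C\le\gamma_{k-C}.
\end{equation}
We only use $k\ge k_0$, where $k_0$ is large. Constants never depend on $k$ or $k_0$, but they may depend on the number of derivatives being estimated. The symbol $P_k$ stands for any quantity of the form $CN_k^C$. A quantity is \emph{negligible} at stage $k$ if it is $O(b_{k+1}^m)$ for every $m$. For instance, $\exp(-\gamma_{k-C}^{1/2})$ is negligible by \eqref{scales}.

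Let $t_*=T/2$, and define
\[
e^{\lambda\Lambda_k}=\frac{b_k}{b_{k+1}^2},\qquad\tau_k=\frac{\Lambda_k+2}{\gamma_k},\qquad t_k=t_*+\sum_{j>k}\tau_j,\qquad I_k=[t_k,t_{k-1}].
\]
We call $I_k$ the $k$-th \emph{stage}. By \eqref{scales}, $\Lambda_k^C\lec\gamma_{k-1}$ for every $C$. On $I_k$ we use the time $s=s_k=\gamma_k(t-t_k)\in[0,\Lambda_k+2]$ and the amplitude
\[
\eps(t)=b_{k+1}^2e^{\lambda s},\qquad\text{so that}\quad b_{k+1}^2\le\eps\lec b_k .
\]

Next we define the shear flow. Let
\[
U(z)=\sum_{k\ge k_0}U_k(z),\qquad U_k(z)=\frac{\gamma_k}{N_k}\UU(N_kz).
\]
The $k$-th \emph{layer} is $\Sigma_k=[1/N_k,4/N_k]$. On $[4/N_{k+1},1/N_{k-1}]$ we have $U=c_k+U_k$, with a constant $|c_k|\le1$. Also $U=0$ for $z\ge4/N_{k_0}$, and $U'\in L^p$ for all $p<\infty$, because $\sum_k\gamma_k^p/N_k<\infty$.

Let $H$ be smooth and nondecreasing, with $H=0$ on $(-\infty,0]$ and $H=1$ on $[1,\infty)$. Let $\chi_0\ge0$ be smooth, equal to $1$ for $|t-t_*|\le T/4$, and positive exactly for $|t-t_*|<T/3$. We define $Y$, even about $t_*$, by $Y(t_*)=0$ and
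\[
\dot Y(t)=\chi_0(t)\sum_{k\ge k_0}\Bigl(b_k^{1/2}H(s_k)+\frac{5\gamma_k}{N_k}H'(s_k-\Lambda_k)\Bigr),\qquad t\ge t_* .
\]
Each summand vanishes near $t_*$, and its $m$-th derivative is $O(\gamma_k^{m+1}/N_k)$. Hence $Y$ is smooth. On $I_k$ the rescaled position $\ell(s)=N_kY(t)$ satisfies
\begin{equation}\label{wall}
0\le\ell(s)-5H(s-\Lambda_k)\le\gamma_k^{-1},\qquad0<\ell'(s)\le C,\qquad\dot Y\gtrsim\eps^{1/2}.
\end{equation}
For the last bound, use $\dot Y\ge b_{k+1}^{1/2}$ for $s\le1$ and $\dot Y\ge b_k^{1/2}$ for $s\ge1$. In particular, $Y(t_{k-1})\ge5/N_k$.

The field
\[
\ou(x,y,t)=\bigl(U(y+Y(t)),\,-\dot Y(t)\bigr)
\]
solves the Euler equations with the pressure $\ddot Yy$, and it vanishes for $|t-t_*|\ge T/3$. In the coordinate $z=y+Y(t)$ the layers are at rest and the lower wall is at $z=Y(t)$. The wall passes through $\Sigma_k$ when $\Lambda_k<s_k<\Lambda_k+1$.

Although $\ou$ is not Lipschitz, its boundary values are smooth. Indeed, $U(1+Y)=0$, while on $I_k$ we have $U(Y)=c_k+\gamma_kN_k^{-1}\UU(\ell)$. For $m\ge1$ the $m$-th time derivative of the latter is $O(\gamma_k^{m+1}/N_k)$, and so it tends to $0$ as $t\to t_*$. The same bounds show that $\ou|_{\p\Omega}\to0$ in $C^\infty$ as $k_0\to\infty$.

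Finally, we choose the frequencies. Let $F_{k_0}=\{\lceil\xi_*N_{k_0}\rceil\}$, and for $k>k_0$ let
\[
F_k=\{n_f,\ n_f+f:\ f\in F_{k-1}\},\qquad n_f=\lceil\xi_*N_k\rceil+4^{L\iota(f)}\gamma_k,
\]
where $\iota(f)\in\{1,\dots,|F_{k-1}|\}$ is the rank of $f$ in $F_{k-1}$. Then $|F_k|\le2^k$, and \eqref{scales} gives $|n-\xi_*N_k|\le\gamma_k^2$ for $n\in F_k$. Two elements of $F_k$ that belong to different pairs $\{n_f,n_f+f\}$ differ by at least $\gamma_k$. The next lemma will keep the waves away from the upper wall.

\begin{lemma}[No low frequencies]\label{L_freq}
For $0\le l\le L$, a nonzero sum of at most $2^l$ elements of $\pm F_k$, with repetitions allowed, has modulus at least $\gamma_{k-l}/2$.
\end{lemma}

\begin{proof}
This is clear if $k=k_0$ or $l=0$. Otherwise write the sum as $\sum_f(p_fn_f+q_f(n_f+f))$ with $\sum_f(|p_f|+|q_f|)\le2^l$, and put $r_f=p_f+q_f$.

Suppose first that some $r_f\ne0$. If $\sum r_f\ne0$, then $|\sum r_fn_f|\ge\xi_*N_k-2^L\gamma_k^2\ge\gamma_k$. If $\sum r_f=0$, then $\sum r_fn_f$ is a nonzero multiple of $\gamma_k$, because $|r_f|<4^L$. In both cases the claim follows, since $|\sum q_ff|\le CN_{k-1}\le\gamma_k/2$.

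If all $r_f=0$, the sum equals $\sum q_ff$ with $\sum|q_f|\le2^{l-1}$, and we conclude by induction.
\end{proof}

\subsection{Approximate solutions}\label{sec_approx}

On $I_k$ we perturb $\ou$ in the half-plane $z\ge Y(t)$. The vorticity perturbations are finite sums $\omega=\sum_n\omega_n(z,t)e^{inx}$, where each $\omega_n$ is smooth on $\{z\ge Y(t)\}$ and is supported in the layers. Given also a trigonometric polynomial $g(x,t)$ with zero mean, we set
\begin{equation}\label{BS}
\psi_n=G_{n,Y}\omega_n+g_ne^{-|n|(z-Y)},\qquad w=(\p_z\psi,-\p_x\psi).
\end{equation}
Thus $\curl w=\omega$, and $w_2=-\p_xg$ on the wall. We use the norms
\[
\|\omega\|_r=\sum_n(1+|n|)^r\|\omega_n\|_{C^r([Y,\infty))},
\]
and similarly for $w$ and $g$. They satisfy $\|\omega\tilde\omega\|_r\lec\|\omega\|_r\|\tilde\omega\|_r$, and $\|w\|\lec\|\omega\|_0+\|g\|_1$.

The vorticity equation for $\ou+w$ is $\mathcal L\omega=-w\cdot\nabla\omega$, where
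\[
\mathcal L\omega=\p_t\omega+U\p_x\omega+U''\p_x\psi .
\]
For each mode, $\mathcal L\omega=h$ is a linear ordinary differential equation in $t$ with a bounded integral operator in $z$. Since $Y$ is increasing, it needs no boundary condition for $\omega$. Picard iteration gives a unique solution, which is smooth if the data are. It is supported in the layers if $h$ and $\omega(t_k)$ are.

Given coefficients $\alpha_n$ with $|\alpha_n|\le b_{k+1}^2$ for $n\in F_k$, we set
\begin{equation}\label{Sg}
S_k=2\operatorname{Re}\sum_{n\in F_k}\alpha_nU_k''(z)e^{-nz}e^{inx},\qquad
g_k=2\gamma_kH'(s_k-\Lambda_k-1)\operatorname{Re}\sum_{f\in F_{k-1}}\frac{\alpha_f}{if}e^{ifx},
\end{equation}
and $g_{k_0}=0$. The function $g_k$ acts at the end of stage $k$, after $\Sigma_k$ has left the domain. All of its derivatives are bounded by $P_kb_k^2$. Also $\|S_k\|_r\le P_kb_{k+1}^2$.

For an initial vorticity $D$ and $\sigma\in\{0,1\}$, we define $\omega^{(1)},\dots,\omega^{(J)}$ on $I_k$ by
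\begin{equation}\label{expansion}
\begin{aligned}
\mathcal L\omega^{(1)}&=0,&\omega^{(1)}(t_k)&=D,&g^{(1)}&=\sigma g_k,\\
\mathcal L\omega^{(m)}&=-\sum_{i+j=m}w^{(i)}\cdot\nabla\omega^{(j)},\quad&\omega^{(m)}(t_k)&=0,\quad&g^{(m)}&=0\qquad(2\le m\le J).
\end{aligned}
\end{equation}
The outcome of the stage is $\Phi_k(D,\sigma)=\sum_{m=1}^J\omega^{(m)}(t_{k-1})$.

\begin{lemma}[Bounds on one stage]\label{L_stage}
If $\|D\|_r\le P_kb_{k+1}^2$ for every $r$, then
\[
\|\omega^{(m)}\|_r+\|w^{(m)}\|_r\le P_k\eps^m\qquad\text{on }I_k
\]
for every $r$. If $\tilde D$ satisfies the same assumption, then for every $r$ there is $r'$ such that the expansions with the same $\sigma$ obey $\|\omega^{(m)}-\tilde\omega^{(m)}\|_r\le P_ke^{\lambda s}\|D-\tilde D\|_{r'}$.
\end{lemma}

The next statement is the precise form of \eqref{parity}.

\begin{prop}[Transfer to the next layer]\label{P_transfer}
There are coefficients $\alpha_n$, with $|\alpha_n|\le b_{k+1}^2$ for $n\in F_k$, such that
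\begin{equation}\label{transfer}
\|\Phi_k(\theta S_k,\sigma)-(\theta^2-\sigma)S_{k-1}\|_r\lec_r b_k^2\gamma_k^{-1/2}
\end{equation}
for all $k>k_0$, $r\ge0$, $\theta\in\{-1,0,1\}$, and $\sigma\in\{0,1\}$. Moreover, let $W$ be the velocity $w^{(1)}$ on $I_{k_0}$ with $(D,\sigma)=(S_{k_0},0)$. Then
\begin{equation}\label{Wlower}
\|W(t)\|\ge b_{k_0}/P_{k_0}\qquad\text{on }I=\{t:\ \Lambda_{k_0}-1\le s_{k_0}\le\Lambda_{k_0}\}.
\end{equation}
\end{prop}

Viscosity enters through the following estimate.

\begin{lemma}[Boundary layer at the outflow]\label{L_layer}
Let $v$ be smooth and divergence-free on $\overline\Omega\times[t',t'']$, with $\p_tv+v\cdot\nabla v+\nabla p=R$ and $|\nabla v|\le\Gamma$. Suppose that $v=a$ on $\{y=1\}$, and that
\[
v_2=a_2<0,\qquad|v_1-a_1|\le|a_2|/8\qquad\text{on }\{y=0\}.
\]
Then, for all small $\nu$ and all $t\in[t',t'']$,
\begin{equation}\label{gronwall}
\|u^\nu(t)-v(t)\|\le2e^{\Gamma(t-t')}\|u^\nu(t')-v(t')\|+2\int_{t'}^te^{\Gamma(t-\tau)}\|R(\tau)\|\dd\tau+C_v\nu^{1/2}.
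\end{equation}
The same holds in the half-plane, if the condition at $y=1$ is replaced by exponential decay of $v-\langle a_2\rangle e_2$ and its derivatives.
\end{lemma}

\subsection{Proof of Theorem~\ref{T1}}\label{sec_T1}

For a set $E\subset\{k_0+2,k_0+3,\dots\}$, we define the boundary data
\[
a^E=\ou-\sum_{k\in E}\p_xg_k\,e_2\quad\text{on }\{y=0\},\qquad a^E=\ou\quad\text{on }\{y=1\},
\]
and denote the solution of \eqref{NS} by $u^\nu[E]$. The data are smooth and have zero flux. We take $k_0$ so large that $\|a^E\|_{C^m}\le\delta$ for all $E$. Note that
\begin{equation}\label{tail}
a^E-a^{E\cap[0,K)}\to0\quad\text{in }C^\infty\text{ as }K\to\infty,\text{ uniformly in }E .
\end{equation}

We first assume that $E$ is finite and nonempty, with $K=\max E$, and we write $u^\nu=u^\nu[E]$. Below, $o(1)$ refers to $\nu\to0$ with $E$ fixed, and it is uniform in time.

Up to the time $t_K$ the data do not depend on $x$. Hence $u^\nu=(u_1^\nu(y,t),-\dot Y)$, with $(\p_t-\dot Y\p_y-\nu\p_y^2)u_1^\nu=0$. The difference $e=u_1^\nu-\ou_1$ vanishes on $\p\Omega$, and so
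\[
\frac12\frac{\mathrm d}{\mathrm dt}\|e\|^2+\nu\|\p_ye\|^2=-\nu\int_\Omega U'(y+Y)\,\p_ye .
\]
Since $U'\in L^2$, we obtain
\begin{equation}\label{shear}
\|u^\nu(t)-\ou(t)\|\lec\nu^{1/2}\qquad\text{for }t\le t_K .
\end{equation}

Let $\sigma_k=1$ if $k\in E$ and $\sigma_k=0$ otherwise. We set $\theta_K=0$, $D_K=0$, and
\[
\theta_{k-1}=\theta_k^2-\sigma_k,\qquad D_{k-1}=\Phi_k(\theta_kS_k,\sigma_k),\qquad k_0<k\le K .
\]
Then $\theta_k\in\{-1,0,1\}$ and $\theta_{k-1}\equiv\theta_k+\sigma_k$ modulo $2$. As $\sigma_{k_0+1}=0$, this gives $\theta_{k_0}=1$ if $|E|$ is odd and $\theta_{k_0}=0$ if $|E|$ is even. By \eqref{transfer},
\begin{equation}\label{Dk}
\|D_k-\theta_kS_k\|_r\lec_rb_{k+1}^2\gamma_{k+1}^{-1/2},
\end{equation}
and so Lemma~\ref{L_stage} applies to $D_k$.

On $I_k$, let $w=\sum_mw^{(m)}$ and $\psi=\sum_m\psi^{(m)}$ be given by \eqref{expansion} with the data $(D_k,\sigma_k)$. In the coordinates $(x,z)$ the field
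\[
\p_tw^{(m)}+U\p_xw^{(m)}+U'w_2^{(m)}e_1+\sum_{i+j=m}w^{(i)}\cdot\nabla w^{(j)}
\]
is curl-free by \eqref{expansion}, and it decays as $z\to\infty$. It is therefore the gradient of a periodic function. Hence $\ou+w$ solves the Euler equations with the residual $\sum_{i+j>J}w^{(i)}\cdot\nabla w^{(j)}$.

To match the data on the upper wall, let $\chi(y)$ be smooth, equal to $1$ for $y\le\frac12$ and to $0$ for $y\ge\frac34$. We put
\[
v_k=\ou+w-\nabla^\perp\bigl((1-\chi)(\psi-\psi_0)\bigr).
\]
Since $\p_z\psi_0=0$ above the layers, $v_k=\ou$ near $y=1$. Each element of $F_k$ is a difference of two elements of $F_{k+1}$, and similarly for $F_{k-1}$. Thus each frequency of $\psi$ is a sum of at most $2J^2$ elements of $\pm F_{k+1}$, and by Lemma~\ref{L_freq} the nonzero ones have modulus at least $\gamma_{k+1-L}/2$. The layers lie in $\{z\le\frac14\}$. By \eqref{BS} and \eqref{expansion}, for $y\ge\frac12$ the functions $\psi-\psi_0$ and $\p_t(\psi-\psi_0)$ and their spatial derivatives are therefore at most $P_k\exp(-\gamma_{k+1-L}/8)$, which is negligible. We conclude that $v_k$ has a residual $R_k$ with
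\[
\|R_k\|\le P_k\eps^{J+1},\qquad\text{and}\qquad|\nabla v_k|\le\gamma_k+P_k\eps\le M\lambda\gamma_k .
\]
On the lower wall, $v_k\cdot e_2=a_2^E\le-\dot Y/2$, while the slip is $|w_1|\le P_k\eps\le\dot Y/16$ by \eqref{wall}. Hence Lemma~\ref{L_layer} applies on $I_k$, with $e^{\Gamma(t-\tau)}=(\eps(t)/\eps(\tau))^M$.

We claim that
\begin{equation}\label{induction}
\|u^\nu(t_k)-v_k(t_k)\|\le b_{k+1}^J+o(1),\qquad k_0\le k\le K .
\end{equation}
For $k=K$ this follows from \eqref{shear}. If it holds for some $k$, then \eqref{gronwall} and $b_{k+1}^J=b_{k+1}^2\eps(t_k)^M$ give
\begin{equation}\label{onstage}
\|u^\nu-v_k\|\le2b_{k+1}^2\eps^M+P_k\eps^{J+1}+o(1)\le3\eps^{M+1}+o(1)\qquad\text{on }I_k .
\end{equation}
If $k>k_0$, then Lemma~\ref{L_stage} and \eqref{Dk} bound the jump at $t_{k-1}$ by
\[
\|v_k(t_{k-1})-v_{k-1}(t_{k-1})\|\lec\|\Phi_k(D_k,\sigma_k)-\Phi_k(\theta_kS_k,\sigma_k)\|_0\le P_kb_k\gamma_{k+1}^{-1/2}.
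\]
By \eqref{scales},
\[
Cb_{k+1}^2+P_kb_k^{J+1}+P_kb_k\gamma_{k+1}^{-1/2}\le b_k^J .
\]
This proves \eqref{induction} for $k-1$, and hence for all $k$.

On the last stage, Lemma~\ref{L_stage} and \eqref{Dk} give $\|v_{k_0}-\ou-\theta_{k_0}W\|\le P_{k_0}b_{k_0}^2$. Together with \eqref{Wlower} and \eqref{onstage}, this shows that for every finite nonempty $E$,
\begin{equation}\label{outcome}
\|u^\nu[E]-\ou-\theta_{k_0}W\|\le\tfrac18\|W\|+o(1)\qquad\text{on }I .
\end{equation}
Here $W$ and $I$ do not depend on $E$, and $\theta_{k_0}$ is the parity of $|E|$.

We now construct an infinite set $E=\{K_1<K_2<\cdots\}$, starting from $K_1=k_0+2$. Suppose that $E_j=\{K_1,\dots,K_j\}$ has been chosen. By \eqref{outcome}, there is $\nu_j<1/j$ such that
\[
\|u^{\nu_j}[E_j]-\ou-(j\bmod2)W\|\le\tfrac16\|W\|\qquad\text{on }I .
\]
By \eqref{tail} and the continuous dependence on the data at the fixed viscosity $\nu_j$, we may choose $K_{j+1}$ so large that $\|u^{\nu_j}[E']-u^{\nu_j}[E_j]\|\le\frac1{12}\|W\|$ on $I$ for every set $E'$ with $E'\cap[0,K_{j+1})=E_j$. The resulting set $E$ satisfies
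\[
\|u^{\nu_j}[E]-\ou-(j\bmod2)W\|_{L^2(\Omega\times I)}\le\tfrac14\|W\|_{L^2(\Omega\times I)}\qquad\text{for all }j .
\]
Let $\phi\in C_c^\infty(\Omega\times\operatorname{int}I)$ have unit $L^2$ norm and satisfy $\iint W\cdot\phi\ge\frac34\|W\|_{L^2(\Omega\times I)}$. Then $\iint(u^{\nu_j}[E]-\ou)\cdot\phi$ is at least $\frac12\|W\|_{L^2(\Omega\times I)}$ for odd $j$, and at most $\frac14\|W\|_{L^2(\Omega\times I)}$ for even $j$. This proves the theorem, with $a=a^E$. \qed

\subsection{Linear estimates}\label{sec_lin}

Here we prove Lemmas~\ref{L_profile} and~\ref{L_stage}.

\begin{proof}[Proof of Lemma~\ref{L_profile}]
We start from Rayleigh's profile $\UU_0(Z)=\min\{\max\{Z-3,-1\},0\}$, for which $\UU_0''=\delta_2-\delta_3$. For $\operatorname{Im}c>0$, let $\Psi$ solve
\begin{equation}\label{rayleigh}
\Psi''=\Bigl(\xi^2+\frac{\UU''}{\UU-c}\Bigr)\Psi
\end{equation}
with $\xi=1$ and $\Psi=e^{-Z}$ for $Z\ge4$. The function $d(c)=\Psi(0)$ is holomorphic and tends to $1$ at infinity. For a smooth profile, a zero of $d$ gives an eigenvalue $-ic$ of $\cA_1$, with the eigenfunction $-\UU''\Psi/(\UU-c)$. For $\UU_0$, the zeros of $d$ are the eigenvalues, in the upper half-plane, of
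\[
\begin{pmatrix}-1+G(2,2)&G(2,3)\\-G(2,3)&-G(3,3)\end{pmatrix},\qquad G=G_{1,0}.
\]
The discriminant is $\frac14(e^{-4}+e^{-6})^2-(e^{-1}-e^{-5})^2<0$, and so there is such a zero.

Now mollify $\UU_0$ with a nonnegative kernel. As the width of the kernel tends to zero, the measures $\UU''/(\UU-c)$ converge weakly and have bounded mass. The solutions $\Psi$ are then uniformly Lipschitz on $[0,4]$ and converge, so $d$ converges locally uniformly. By Hurwitz's theorem the zero persists for a sufficiently narrow kernel, which we fix. This defines $\UU$.

The operator $\cA_\xi$ is the sum of $-i\xi\UU$, which generates a group of isometries, and a compact operator of norm at most $C\min\{|\xi|,|\xi|^{-1}\}$. Its spectrum in the open right half-plane therefore consists of isolated eigenvalues of finite multiplicity. The largest real part of the spectrum is upper semicontinuous in $\xi$ and tends to $0$ as $|\xi|\to0$ or $\infty$. It thus attains a maximum $\lambda>0$ at some $\xi_*$, and we may take $\xi_*>0$ by complex conjugation.

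If $|\xi|$ is small or large, the upper bound in \eqref{semigroup} follows from Duhamel's formula. Given any other $\xi_0$, choose $\lambda'\in(0,\lambda)$ such that $\cA_{\xi_0}$ has no spectrum with real part $\lambda'$. For $\xi$ near $\xi_0$, the Riesz projection onto the spectrum to the right of $\lambda'$ is uniformly bounded and has a constant finite rank $m$. On its range the group is bounded by $C(1+s)^me^{\lambda s}$, as for any bounded family of $m\times m$ matrices whose eigenvalues have real parts at most $\lambda$. On its kernel, integration of the resolvent over a fixed contour gives the bound $Ce^{\lambda's}$. The upper bound follows by compactness.

For the lower bound, let $\cA_{\xi_*}\rho=-i\xi_*c\rho$ with $\xi_*\operatorname{Im}c=\lambda$ and $\rho\ne0$. Put $\Psi=G_{\xi_*,0}\rho$ and $\varphi=\Psi/(\UU-c)$. Then $\rho=-\UU''\varphi$, so that $\UU\varphi+G_{\xi_*,0}(\UU''\varphi)=c\varphi$. Thus $\varphi$ is an eigenfunction of the transpose of $\cA_{\xi_*}$, and
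\[
\int\varphi\,e^{s\cA_{\xi_*}}(\UU''e^{-\xi_*Z})\dd Z=-e^{-i\xi_*cs}\int e^{-\xi_*Z}\rho\dd Z=-e^{-i\xi_*cs}\,\Psi'(0).
\]
Finally, $\Psi'(0)\ne0$, since $\Psi$ is a nontrivial solution of \eqref{rayleigh} with $\Psi(0)=0$.
\end{proof}

For the rest of Section~2 we work on a fixed stage $I_k$ and write $\gamma,N,\Lambda$ for $\gamma_k,N_k,\Lambda_k$. We split a mode as $\omega_n=\omega_n^\ri+\omega_n^\ro$. The \emph{inner} part $\omega^\ri_n$ is supported in $\Sigma_k$, and the \emph{outer} part $\omega_n^\ro$ in the layers $\Sigma_j$ with $j<k$.

\begin{lemma}[Growth of one mode]\label{L_mode}
Let $n\in\R$, and let $\p_t\omega_n+in(U\omega_n+U''G_{n,Y}\omega_n)=h_n$ on $I_k$. Then, with the norms of $L^1(Y,\infty)$,
\begin{align}
\|\omega_n(t)\|_{L^1}&\le\Lambda^C\Bigl(e^{\lambda s}\|\omega_n(t_k)\|_{L^1}+\int_{t_k}^te^{\lambda\gamma(t-t')}\|h_n(t')\|_{L^1}\dd t'\Bigr),\label{L1}\\
\frac{\mathrm d}{\mathrm dt}\|\omega_n^\ro\|_{L^1}&\le C\gamma_{k-1}\bigl(\|\omega_n^\ro\|_{L^1}+e^{-|n|/(2N_{k-1})}\|\omega_n^\ri\|_{L^1}\bigr)+\|h_n^\ro\|_{L^1}.\label{outer}
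\end{align}
The bound \eqref{L1} also holds if the outer layers are deleted.
\end{lemma}

\begin{proof}
The term $inU\omega_n$ does not change $|\omega_n|$, and the motion of the wall can only decrease the $L^1$ norm. Since $\|U_j''\|_{L^1}=2\gamma_j$, the inequality \eqref{outer} follows from \eqref{Gbounds}. In the same way, $\frac{\mathrm d}{\mathrm dt}\|\omega_n\|_{L^1}\le C\gamma\|\omega_n\|_{L^1}+\|h_n\|_{L^1}$, which takes care of the interval $\Lambda\le s\le\Lambda+2$.

By Duhamel's formula, it remains to consider $h_n=0$ on an interval $s'\le s\le\Lambda$. Put
\[
\xi=n/N,\qquad\rho(Z,s)=N^{-1}e^{inc_k(t-t_k)}\omega_n^\ri(Z/N,t).
\]
Here $\ell\le\gamma^{-1}$, and $|\xi(G_{\xi,\ell}-G_{\xi,0})|\lec\ell$ on $[1,4]^2$, uniformly in $\xi$. Therefore
\begin{equation}\label{pert}
\|\p_s\rho-\cA_\xi\rho\|_{L^1}\lec\gamma^{-1}\|\rho\|_{L^1}+\|\omega_n^\ro\|_{L^1}.
\end{equation}
Let $X^\ri$ and $X^\ro$ be the suprema over $[s',\Lambda]$ of $e^{-\lambda(s-s')}\|\omega_n^\ri\|_{L^1}$ and $e^{-\lambda(s-s')}\|\omega_n^\ro\|_{L^1}$, and let $X_0$ be the norm of $\omega_n$ at $s'$. By \eqref{semigroup}, \eqref{pert}, and \eqref{outer},
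\[
X^\ri\le\Lambda^C(X_0+\gamma^{-1}X^\ri+X^\ro),\qquad X^\ro\le X_0+C\gamma_{k-1}\gamma^{-1}(X^\ri+X^\ro).
\]
Since $\Lambda^C\gamma_{k-1}/\gamma\to0$, we obtain $X^\ri+X^\ro\le\Lambda^CX_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L_stage}]
We show that for every $r$ there is $r'$ such that the solution of $\mathcal L\omega=h$ with the boundary value $g$ satisfies
\begin{equation}\label{smooth}
\|\omega(t)\|_r+\|w(t)\|_r\le P_k\Bigl(e^{\lambda s}\|\omega(t_k)\|_{r'}+\sup_{t_k\le t'\le t}e^{\lambda\gamma(t-t')}\bigl(\|h(t')\|_{r'}+\|g(t')\|_{r'}\bigr)\Bigr).
\end{equation}
The contribution of $g$ to $U''\p_x\psi$ may be included in $h$. Then \eqref{L1} bounds $\omega_n$ in $L^1$, and hence $\psi_n$ in $C^1$. For higher derivatives we use
\[
\omega_n(t)=e^{-inU(t-t_k)}\omega_n(t_k)+\int_{t_k}^te^{-inU(t-t')}(h_n-inU''\psi_n)(t')\dd t',\qquad\psi_n''=n^2\psi_n-\omega_n .
\]
The derivatives of $U$ on $[Y(t_k),\infty)$ are bounded by $P_k$. Thus a $C^j$ bound on $\psi_n$ gives a $C^j$ bound on $\omega_n$, and then a $C^{j+2}$ bound on $\psi_n$. Each step costs a factor $P_k$ and a power of $1+|n|$. Summing in $n$, we get \eqref{smooth}.

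On the support of $g_k$ we have $\|g_k\|_r\le P_kb_k^2\le P_k\eps$. The first claim of the lemma now follows from \eqref{smooth} by induction on $m$. The second follows in the same way by subtracting the two expansions, since $P_k\eps\lec1$.
\end{proof}

\subsection{The transfer estimate}\label{sec_transfer}

Here we prove Proposition~\ref{P_transfer}. We write $Z=Nz$. All functions of $(Z,s)$ are considered for $Z\in[1,4]$ with $Z\ge\ell(s)$.

\medskip\noindent\emph{Step 1. The linear waves.} Let $\eta_*$ solve
\begin{equation}\label{eta}
\p_s\eta_*=-i\xi_*(\UU\eta_*+\Psi_*),\qquad\Psi_*=G_{\xi_*,\ell}(\UU''\eta_*),\qquad\eta_*|_{s=0}=e^{-\xi_*Z}.
\end{equation}
Then $\rho_*=\UU''\eta_*$ solves the rescaled equation of Lemma~\ref{L_mode} with the outer layers deleted. Hence $\|\rho_*\|_{L^1}\le\Lambda^Ce^{\lambda s}$. For $s\le\Lambda$, the bounds \eqref{semigroup} and \eqref{pert} show that $\rho_*$ differs from $e^{s\cA_{\xi_*}}\rho_*(0)$ by at most $\gamma^{-1}\Lambda^Ce^{\lambda s}$ in $L^1$. Therefore
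\begin{equation}\label{rholower}
\|\rho_*(s)\|_{L^1}\gtrsim e^{\lambda s},\qquad0\le s\le\Lambda .
\end{equation}

For $n\in F_k$, let $\omega^{[n]}e^{inx}$ solve $\mathcal L\omega=0$ with $g=0$ and $\omega^{[n]}(t_k)=U_k''e^{-nz}$. Its outer part is negligible in $L^1$, by \eqref{L1}, \eqref{outer}, and $\gamma_{k-1}\tau_k\le1$. By \eqref{smooth}, every $C^r$ norm is bounded by a power of $b_{k+1}^{-1}$. Interpolation then shows that the outer part is negligible in every $C^r$.

On $\Sigma_k$ we have, with $\xi=n/N$,
\[
\omega^{[n]}=\gamma Ne^{-inc_k(t-t_k)}\UU''\eta,\qquad\psi^{[n]}=\frac\gamma Ne^{-inc_k(t-t_k)}\Psi,
\]
where $\p_s\eta=-i\xi(\UU\eta+\Psi)$ and $\eta|_{s=0}=e^{-\xi Z}$. The difference $\Psi-G_{\xi,\ell}(\UU''\eta)$ is negligible. We claim that
\begin{equation}\label{etabounds}
\|\eta\|_{C^1}+\|\Psi\|_{C^1}\le\Lambda^Ce^{\lambda s},\qquad|\eta-\eta_*|\le\gamma^{-1}\Lambda^Ce^{\lambda s}.
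\end{equation}
The bound on $\Psi$ follows from \eqref{L1}, and the bound on $\eta$ by integrating its equation in $s$. Since $|\xi-\xi_*|\le\gamma^{-1}$, the function $\UU''(\eta-\eta_*)$ solves the equation of $\rho_*$ with initial value $O(\gamma^{-1})$ and source $O(\gamma^{-1}\Lambda^Ce^{\lambda s})$ in $L^1$. Thus \eqref{L1} gives $|\Psi-\Psi_*|\le\gamma^{-1}\Lambda^Ce^{\lambda s}$, and one more integration in $s$ gives the last bound.

We choose $\alpha_n=b_{k_0+1}^2$ for the single element $n$ of $F_{k_0}$. By \eqref{rholower} and \eqref{etabounds} with $k=k_0$, the vorticity $\omega$ of $W$ satisfies $\|\omega\|\ge b_{k_0}/P_{k_0}$ on $I$. It is compactly supported in $\Omega$ there, and $\|\nabla\omega\|\le P_{k_0}b_{k_0}$. Hence \eqref{Wlower} follows from $\|\omega\|^2\le\|W\|\|\nabla\omega\|$. From now on, $k>k_0$.

\medskip\noindent\emph{Step 2. The pseudomomentum.} We set $Q(s)=\int_{\ell(s)}^\infty\UU''|\eta_*|^2\dd Z$ and show that
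\begin{equation}\label{Qlower}
-\int_0^{\Lambda+2}Q(s)\dd s\gtrsim e^{2\lambda\Lambda}.
\end{equation}
By \eqref{eta}, $\p_s|\eta_*|^2=2\xi_*\operatorname{Im}(\Psi_*\overline{\eta_*})$. The integral $\int\UU''\Psi_*\overline{\eta_*}=\int\overline{\rho_*}\,G_{\xi_*,\ell}\rho_*$ is real. Hence $Q$ changes only through the wall,
\[
Q'(s)=-\ell'(s)\,\UU''(\ell(s))\,|\eta_*(\ell(s),s)|^2 .
\]
For $Z\in[1,4]$, let $s(Z)\in(\Lambda,\Lambda+1)$ be the time at which $\ell=Z$, and let $\eta^{\rm ex}(Z)=\eta_*(Z,s(Z))$ be the outgoing value. Since $Q(\Lambda+2)=0$, we have $Q(s)=\int_{\ell(s)}^\infty\UU''|\eta^{\rm ex}|^2\dd Z$. Therefore
\[
\int_0^{\Lambda+2}Q\dd s=s(\tfrac52)\,Q(0)+\int_1^4\bigl(s(Z)-s(\tfrac52)\bigr)\,\UU''\,|\eta^{\rm ex}|^2\dd Z .
\]
The first term is $O(\Lambda)$. By the sign properties of $\UU''$ and $0<\ell'\le C$, we have $(s(Z)-s(\frac52))\UU''\le-|\UU''|/C$.

To bound $\eta^{\rm ex}$ from below, note that
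\[
\frac{\mathrm d}{\mathrm ds}\|\rho_*\|_{L^1}\ge-C\|\rho_*\|_{L^1}-\ell'\,|\rho_*(\ell,s)|,
\]
and that the norm vanishes at $s=\Lambda+1$. Integrating over $[\Lambda,\Lambda+1]$ and using \eqref{rholower}, we get
\[
e^{\lambda\Lambda}\lec\int|\UU''||\eta^{\rm ex}|\dd Z\lec\Bigl(\int|\UU''||\eta^{\rm ex}|^2\dd Z\Bigr)^{1/2}.
\]
This proves \eqref{Qlower}.

\medskip\noindent\emph{Step 3. The interaction of a pair.} Fix $f\in F_{k-1}$. Let $n_1=n_f$ and $n_2=n_f+f$, and let $\xi_j,\eta_j,\Psi_j$ be the corresponding objects from Step~1. Put $\kappa=f/N=\xi_2-\xi_1\le\gamma^{-1}$. Let $\tilde\omega e^{ifx}$ solve $\mathcal L\omega=he^{ifx}$ with zero data, where
\[
h=-(if,\p_z)\cdot\bigl(w^{[n_2]}\overline{\omega^{[n_1]}}+\overline{w^{[n_1]}}\omega^{[n_2]}\bigr)
\]
and $w^{[n]}=(\p_z\psi^{[n]},-in\psi^{[n]})$. The outer part of $h$ is negligible. For the inner part we use the identity
\[
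-i\xi_2\Psi_2\overline{\eta_1}+i\xi_1\overline{\Psi_1}\eta_2=(\p_s+i\kappa\UU)(\eta_2\overline{\eta_1}).
\]
Together with \eqref{etabounds}, it gives
\[
h^\ri=-\gamma^2N^2e^{-ifc_k(t-t_k)}\Bigl(\p_Z\p_s(\UU''\eta_2\overline{\eta_1})+O(\kappa\Lambda^Ce^{2\lambda s})\Bigr).
\]
In particular, \eqref{L1} yields $\|\tilde\omega\|_{L^1}\le\gamma N\Lambda^Ce^{2\lambda s}$.

On $\Sigma_k$, the terms $fU_k\tilde\omega$ and $fU_k''G_{f,Y}\tilde\omega$ are bounded in $L^1$ by $C\gamma\kappa\|\tilde\omega\|_{L^1}$, where we used the first inequality in \eqref{Gbounds}. Integrating the equation in time, we obtain
\[
\tilde\omega^\ri=-\gamma N^2e^{-ifc_k(t-t_k)}\Bigl(\p_Z\bigl(\UU''(\eta_2\overline{\eta_1}-e^{-(\xi_1+\xi_2)Z})\bigr)+O(\kappa\Lambda^Ce^{2\lambda s})\Bigr),
\]
with the error measured in $L^1(\mathrm dZ)$. Above $\Sigma_k$, the stream function of $\tilde\omega^\ri$ is exactly $q_f(t)e^{-fz}$, where
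\[
q_f=e^{fY}\int_Y^\infty\frac{\sinh f(z-Y)}f\,\tilde\omega^\ri\dd z .
\]
On $\Sigma_k$ the weight in this formula equals $N^{-1}(Z-\ell)(1+O(\kappa))$. Also $|fc_k(t-t_k)|\lec N_{k-1}\tau_k\le\gamma^{-2/3}$. Integrating by parts in $Z$ and using \eqref{etabounds}, we find
\[
q_f=\gamma\bigl(Q(s)+O(1+\gamma^{-1/2}e^{2\lambda s})\bigr).
\]
Define $\beta_f=-if\int_{I_k}q_f\dd t$. Since $f$ is large, \eqref{Qlower} implies
\begin{equation}\label{beta}
|\beta_f|\ge e^{2\lambda\Lambda},\qquad\int_{I_k}|q_f|\dd t\le\Lambda^C|\beta_f| .
\end{equation}

\medskip\noindent\emph{Step 4. The effect on the outer layers.} Suppose that the outer part of a mode with frequency $f\in F_{k-1}$ starts from zero and solves
\[
\p_t\omega^\ro+if(U\omega^\ro+U''G_{f,Y}\omega^\ro)=-ifq(t)U''e^{-fz}+h^\ro,
\]
where $h^\ro$ is negligible. On $C^r$ functions supported in the outer layers, the operator $f(U+U''G_{f,Y})$ has norm at most $P_{k-1}$. The length of the stage is $\tau_k\le P_{k-1}/\gamma$. Moreover, $e^{-fz}\le e^{-\gamma_{k-1}}$ on the layers $\Sigma_j$ with $j<k-1$. Duhamel's formula thus gives, up to a negligible error,
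\begin{equation}\label{imprint}
\Bigl\|\omega^\ro(t_{k-1})+if\Bigl(\int_{I_k}q\dd t\Bigr)U_{k-1}''e^{-fz}\Bigr\|_{C^r}\le\frac{P_{k-1}}\gamma\int_{I_k}|q|\dd t .
\end{equation}

\medskip\noindent\emph{Step 5. Conclusion.} Suppose that the coefficients $0<|\alpha_f|\le b_k^2$, $f\in F_{k-1}$, have been chosen. We define
\[
\alpha_{n_f}=|\alpha_f/\beta_f|^{1/2},\qquad\alpha_{n_f+f}=\frac{\alpha_f}{\beta_f\alpha_{n_f}} .
\]
By \eqref{beta}, both have modulus at most $b_ke^{-\lambda\Lambda}=b_{k+1}^2$. It remains to examine the terms of $\Phi_k(\theta S_k,\sigma)$. Only their outer parts are in the domain at the time $t_{k-1}$.

In $\omega^{(1)}$, the contribution of $\theta S_k$ is negligible by Step~1. The contribution of $\sigma g_k$ is covered by \eqref{imprint}, with
\[
q=\sigma\gamma H'(s-\Lambda-1)\,e^{fY}\frac{\alpha_f}{if},\qquad e^{fY}=1+O(\gamma^{-1}).
\]
It equals $-\sigma S_{k-1}+O(P_{k-1}b_k^2\gamma^{-1})$.

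In $\omega^{(2)}$, the terms involving $g_k$ are $O(P_kb_k^3)$ by \eqref{smooth}. The remaining terms have sources with negligible outer parts. Their frequencies are $0$, or $\pm f$ with $f\in F_{k-1}$, or have modulus at least $\gamma$. For the frequency $0$, the outer part is the time integral of its source, and so it is negligible. For the frequencies of modulus at least $\gamma$, it is negligible by \eqref{outer} and interpolation, as in Step~1. Each frequency $f$ arises from exactly one pair, and this mode is $\theta^2\alpha_{n_f+f}\overline{\alpha_{n_f}}\,\tilde\omega=\theta^2\alpha_f\beta_f^{-1}\tilde\omega$. By \eqref{beta} and \eqref{imprint}, these modes and their conjugates add up to $\theta^2S_{k-1}+O(P_{k-1}b_k^2\gamma^{-1})$.

Finally, $\omega^{(m)}=O(P_kb_k^3)$ for $m\ge3$, by Lemma~\ref{L_stage}. All these bounds hold in every norm $\|\cdot\|_r$. Since $P_{k-1}\gamma^{-1}+P_kb_k\lec\gamma^{-1/2}$, we obtain \eqref{transfer}. \qed

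\subsection{The boundary layer estimate}\label{sec_layer}

Here we prove Lemma~\ref{L_layer}, using the corrector of \cite{TW}. The constants in this subsection may depend on $v$. Let $V=-a_2$ and $\mu=v_1-a_1$ on $\{y=0\}$, and put
\[
\Theta=-\nabla^\perp\Bigl(\chi(y)\frac{\nu\mu}V\bigl(1-e^{-Vy/\nu}\bigr)\Bigr).
\]
Then $v+\Theta$ is divergence-free and equals $a$ on $\p\Omega$. Let $\mathcal E=\nu+e^{-cy/\nu}$, where $c=\frac12\min V$. A direct computation on the support of $\chi$ gives
\[
\p_y\Theta_1=\frac{\mu V}\nu e^{-Vy/\nu}+O(\nu),\qquad
|\Theta|+|\p_t\Theta|+|\p_x\Theta|+|\p_y\Theta_2|+|\nu\Delta\Theta+V\p_y\Theta|\lec\mathcal E .
\]
Also $|v_2+V|+|\Theta_2|\lec y$. Since $\|\mathcal E\|_{L^2(\TT\times(0,1))}\lec\nu^{1/2}$, the field $v+\Theta$ solves the Navier--Stokes equations with the residual $R+O(\nu^{1/2})$ in $L^2$.

The difference $e=u^\nu-v-\Theta$ vanishes on $\p\Omega$, and so
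\[
\frac12\frac{\mathrm d}{\mathrm dt}\|e\|^2+\nu\|\nabla e\|^2\le\Gamma\|e\|^2+\int_\Omega|\nabla\Theta||e|^2+\bigl(\|R\|+C\nu^{1/2}\bigr)\|e\| .
\]
We have $y^2\frac{|\mu|V}\nu e^{-Vy/\nu}\le\nu\frac{|\mu|}V\le\frac\nu8$ and $y^2e^{-cy/\nu}\lec\nu^2$. Hardy's inequality $\|e/y\|\le2\|\p_ye\|$ therefore gives
\[
\int_\Omega|\nabla\Theta||e|^2\le\Bigl(\frac\nu2+C\nu^2\Bigr)\|\nabla e\|^2+C\nu\|e\|^2 .
\]
For small $\nu$ we obtain $\frac{\mathrm d}{\mathrm dt}\|e\|\le(\Gamma+C\nu)\|e\|+\|R\|+C\nu^{1/2}$. As $\|\Theta\|\lec\nu^{1/2}$, this implies \eqref{gronwall}. \qed

\section{The Euler limits in the half-plane}

Here we prove Theorem~\ref{T2}. We use the data $a^E$ on $\{y=0\}$ and the approximate solutions $v_k=\ou+w$ from Section~\ref{sec_T1}. No cutoff is needed now, and all estimates of that section remain valid. Let $T_1=t_{k_0-1}$.

Let $E$ be finite and nonempty, with $K=\max E$. We define an exact solution $u^E$ of \eqref{E}. For $t\le t_K$ we put $u^E=\ou$. On $[t_K,T_1]$ we solve the vorticity equation with the smooth, compactly supported initial value $\curl\ou(t_K)$, recovering $u^E+\dot Ye_2$ from \eqref{BS} with $g=\sum_{k\in E}g_k$. Every velocity field obtained in this way has $u_2=a_2^E<0$ on the wall, and so its backward trajectories stay in $\overline\Omega$. The classical construction of planar Euler flows (see \cite{W}, and \cite{Y} for permeable walls) thus applies with no boundary condition for the vorticity. Namely, the vorticity is constant along trajectories, its supremum controls the H\"older norm of the backward flow, and Schauder estimates propagate all derivatives. We obtain a smooth solution on $[t_K,T_1]$, with
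\begin{equation}\label{Lp}
\|\curl u^E(t)\|_{L^p}\lec\|U'\|_{L^p},\qquad p<\infty .
\end{equation}

On $I_k$, the difference $e=u^E-v_k$ has $e_2=0$ on the wall, and
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|e\|^2+\frac12\int_{\p\Omega}|a_2^E||e|^2\le\Gamma\|e\|^2+\|R_k\|\|e\| .
\]
Hence \eqref{gronwall} holds for $u^E$ in place of $u^\nu$, without the last term. The proofs of \eqref{onstage} and \eqref{outcome} then give
\begin{equation}\label{exact}
\|u^E-v_k\|\le3\eps^{M+1}\ \text{ on }I_k,\qquad\|u^E-\ou-(|E|\bmod2)W\|\le\tfrac18\|W\|\ \text{ on }I .
\end{equation}
The Gagliardo--Nirenberg and div-curl inequalities yield $\|e\|_{L^\infty}\lec\|e\|^{1/3}(\|\curl e\|_{L^4}+\|e\|)^{2/3}$. By \eqref{Lp}, \eqref{exact}, and $M\ge2$, we obtain
\begin{equation}\label{Linfty}
\|u^E-\ou\|_{L^\infty}\le P_k\eps\qquad\text{on }I_k,
\end{equation}
with constants independent of $E$.

The bound \eqref{Linfty} has two consequences. First, between the times $t_*$ and $t_{k-1}$ the $z$ coordinate of a particle changes by at most $\sum_{j\ge k}P_jb_j\le b_k^{1/2}$. Since $Y(t_{k-1})\ge5/N_k$, the vorticity that started in $\Sigma_k$ has left the domain by the time $t_{k-1}$. In particular $u^E(T_1)=\ou(T_1)=-\dot Y(T_1)e_2$, and we set $u^E=\ou$ for $t\ge T_1$.

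Second, by \eqref{wall} the slip of $u^E$ is at most $|a_2^E|/8$. Thus Lemma~\ref{L_layer} applies to $v=u^E$ on $[t_K,T_1]$, with $R=0$. Before the time $t_K$ we have \eqref{shear}. After the time $T_1$ the norm $\|u^\nu[E]-\ou\|$ does not increase, because $\ou$ is then constant in space. Hence
\[
\sup_{t\in[0,T]}\|u^\nu[E]-u^E\|\to0\qquad\text{as }\nu\to0 .
\]
As at the end of Section~\ref{sec_T1}, we can now choose $E=\{K_1<K_2<\cdots\}$ and $\nu_j\to0$ such that
\begin{equation}\label{diag}
\sup_{t\in[0,T]}\|u^{\nu_j}[E]-u^{E_j}\|\le1/j,\qquad E_j=\{K_1,\dots,K_j\}.
\end{equation}

The vorticities of $u^{E_j}$ are supported in $\{y\le1\}$ and are bounded in every $L^p$, $p<\infty$. By the vorticity equation they are equicontinuous in time with values in the weak topology of $L^p$. The Biot--Savart operator \eqref{BS} is compact from such vorticities to $L^2\cap C^\alpha$ when $\alpha<1-2/p$, and $a^{E_j}\to a^E$ in $C^\infty$. Along subsequences of even and of odd $j$, the fields $u^{E_j}+\dot Ye_2$ therefore converge in $C([0,T];L^2\cap C^\alpha)$ for all $\alpha<1$. Denote the limits of $u^{E_j}$ by $u^0$ and $u^1$.

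These limits solve the Euler equations and have the normal velocity $a^E\cdot\mathsf n$. They equal $\ou$ for $t\le t_*$, which includes all times of inflow. Thus they solve \eqref{E}. They are different by \eqref{exact}, and \eqref{diag} gives the claimed convergence after relabeling the viscosities.

It remains to check smoothness for $t>t_*$. Fix $k$. On $[t_*,t_k]$, the vorticity of $u^{E_j}$ that started in the layers $\Sigma_i$ with $i\le k$ stays in $\{z\ge1/(2N_k)\}$ and is bounded by $\gamma_k$. The remaining vorticity stays in $\{z\le1/(4N_k)\}$. The velocity induced by the latter and by $g$ is bounded, and it is harmonic in $\{z>1/(4N_k)\}$. Hence all its spatial derivatives are bounded on $\{z\ge1/(2N_k)\}$, uniformly in $j$. The classical estimates recalled above then bound all derivatives of the first part of the vorticity on $[t_*,t_k]$, uniformly in $j$. At the time $t_k$ the second part has left the domain, and the same estimates bound $u^{E_j}$ in every $C^m$ on $[t_k,T]$. Since $t_k\to t_*$, the limits $u^0$ and $u^1$ are smooth for $t>t_*$. \qed

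\end{document}
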